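\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\DB}{\underline\Omega}
\newcommand{\tV}{\widetilde V}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{Rational curves and obstructions for singular Calabi--Yau and Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

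\begin{abstract}
A Calabi--Yau variety with canonical local complete intersection singularities has unobstructed deformations if every subvariety of its singular locus is of general type. An obstructed Fano variety with such singularities is singular along a rational curve of small degree. Both statements come from a cone theorem for the sheaf $T^1$.
\end{abstract}

\maketitle

Calabi--Yau and Fano manifolds have smooth Kuranishi spaces. Their moduli spaces also contain varieties with canonical singularities, and there smoothness can fail. Gross [G2] found obstructed Calabi--Yau varieties with canonical hypersurface singularities along a curve.

Apart from the symplectic case, the known positive results are of two kinds. In the first, the singularities that can deform are isolated. This line runs from Kawamata, Tian and Ran [K1], [Ti], [R2], through Namikawa and Gross [Na], [G1], to recent work of Imagi, Friedman and Tenie [I], [Fr], [Te]. In the second, due to Friedman and Laza [FL1], [FL2] and extended by Ning [Ni], the singular locus may have any dimension, but the singularities must be 1-Du Bois. That local condition already excludes a curve of $A_1$ points on a threefold.

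One would like to know which feature of a positive-dimensional singular locus makes obstructions possible. We give an answer in terms of its birational geometry, with no condition on the transversal type or on the way it degenerates. The main point is that the part of $T^1$ not controlled by the Du Bois complex lives on finitely many subvarieties, on which $T^1$ satisfies an adjunction formula. Mori theory then shows that $T^1$ is positive unless these subvarieties contain rational curves or fail to be of general type. For Fano varieties only the rational curves matter. For Calabi--Yau varieties we do not know whether the second alternative is really needed.

We work over $\C$, and write $\DB^p_X$ for the graded pieces of the Du Bois complex.

\begin{definition}
A variety $X$ is {\rm admissible} if it is projective and has canonical local complete intersection singularities. For such $X$, let $Z\subset\operatorname{Sing}X$ be the closed set where $\Omega^1_X\to\DB^1_X$ is not a quasi-isomorphism. Put
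$$
T^1=\mathcal Ext^1(\Omega^1_X,\cO_X),\qquad \pi:P=\operatorname{Proj}\Sym T^1\to X,\qquad L=\cO_P(1).
$$
Let $e$ be the largest dimension of a subvariety of $\pi^{-1}(Z)$ that $\pi$ does not contract to a point, with $e=0$ if there is none.
\end{definition}

\begin{remarks}
1. An admissible variety has rational, hence Du Bois, singularities. So $Z$ is the locus where $X$ is not 1-Du Bois.

2. If $X$ has hypersurface singularities, then $P$ is the singular scheme of $X$ and $L=T^1$. If this holds away from a finite set, then $e=\dim Z$ (for $Z\ne\emptyset$). In particular $e\le1$ for threefolds, because canonical singularities are Du Val in codimension 2.
\end{remarks}

\begin{theorem}
Let $X$ be admissible.
\begin{enumerate}
\item[(i)] Suppose that $\omega_X\cong\cO_X$ and that every positive-dimensional subvariety of $Z$ is of general type. Then $X$ has unobstructed deformations.
\item[(ii)] Suppose that $-K_X$ is ample and that $-K_X\cdot C\ge2e$ for every rational curve $C\subset Z$. Then $\Ext^2(\Omega^1_X,\cO_X)=0$, so $X$ has unobstructed deformations.
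\item[(iii)] Suppose that $-K_X$ is nef and that $X$ has hypersurface singularities. Then the line bundle $T^1|_Z$ is nef unless it has negative degree on some rational curve.
\end{enumerate}
\end{theorem}

\begin{remarks}
1. For admissible varieties, the theorems on isolated singularities quoted above fall under the case where $Z$ is finite. Those of Friedman and Laza are the case $Z=\emptyset$.

2. Some hypothesis is needed in (i). Gross's examples are admissible, and they are singular along a rational curve.

3. By (ii), an admissible Fano variety with no rational curve in its singular locus is unobstructed. So is one with hypersurface singularities and index at least $2\dim\operatorname{Sing}X$. An obstructed admissible Fano threefold is singular along a rational curve of anticanonical degree one.

4. Unobstructedness passes to the quotient of $X$ by a finite group acting freely outside a set of codimension 3. Indeed, by Schlessinger's depth argument, used as in [R2], deformations of the quotient are the equivariant deformations of $X$.
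\end{remarks}

\noindent{\it Proof of theorem.} Let $n=\dim X$. Embed $X$ in a projective space $M$, with codimension $c$, ideal $I$ and normal bundle $\cN$. The local cohomology sheaf $\mathcal H^c_X(\cO_M)$ underlies a mixed Hodge module on $X$. Its Hodge filtration $F_p$ is contained in the filtration $O_p$ by sections killed by $I^{p+1}$. We use three facts from [MP].

\begin{itemize}
\item Since $X$ is Du Bois, $F_0=O_0$.
\item The support of $O_1/F_1$ is $Z$.
\item The complex
$$
\cK=[\,\omega_M\otimes T_M\otimes F_0\longrightarrow\omega_M\otimes F_1/F_0\,],
$$
placed in degrees $0,1$, is dual to $\DB^1_X$. In particular $\HH^i(\cK)$ is dual to $\HH^{n-i}(\DB^1_X)$.
\end{itemize}

Note that $\cK[1]$ is a graded piece of the de Rham complex of the Hodge module. The same construction with $O$ in place of $F$ gives $[T_M|_X\to\cN]\otimes\omega_X$, which represents $R\mathcal Hom(\Omega^1_X,\omega_X)$. So the formula
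$$
\omega_X\otimes\cG=\omega_M\otimes O_1/F_1
$$
defines a quotient $\cG$ of $T^1$ with support $Z$, and there is an exact sequence
\begin{equation}
\HH^2(\cK\otimes\omega_X^{-1})\longrightarrow\Ext^2(\Omega^1_X,\cO_X)\longrightarrow H^1(X,\cG).\tag{$*$}
\end{equation}
The first term causes no obstructions. In the Calabi--Yau case this is seen by lifting topological classes, as in [FL1] and [Fr].

\begin{lemma}
Assume $H^1(X,\cG)=0$. If $-K_X$ is ample, then $\Ext^2(\Omega^1_X,\cO_X)=0$. If $\omega_X\cong\cO_X$, then $X$ has unobstructed deformations.
\end{lemma}

\begin{proof}
If $-K_X$ is ample, the first term of $(*)$ is zero by Saito's vanishing theorem ([S1], 2.33).

Now let $\omega_X\cong\cO_X$, and use the classical topology. The Hodge--Du Bois spectral sequence degenerates. Hence the sequence
$$
0\to\HH^{n-2}(\DB^1_X)\to\HH^{n-1}(\DB^{\le1}_X)\to H^{n-1}(\cO_X)\to0
$$
is exact, and $H^{n-1}(X,\C)$ maps onto its middle term.

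Let $X_A$ be a deformation of $X$ over an Artin local $\C$-algebra $A$. We claim that
$$
\rho_A:H^{n-2}(\Omega^1_{X_A/A})\longrightarrow\HH^{n-2}(\DB^1_X)
$$
is onto. Lift a given class on the right to $\eta\in H^{n-1}(X,\C)$. Then $\eta$ maps to zero in $H^{n-1}(\cO_X)$. By [DJ], the modules $H^i(\cO_{X_A})$ are free and commute with base change. So $H^{n-1}(X,A)\to H^{n-1}(\cO_{X_A})$ is a split surjection, and $\eta$ lifts to its kernel. The image of this lift in $\HH^{n-1}(\cO_{X_A}\to\Omega^1_{X_A/A})$ comes from $H^{n-2}(\Omega^1_{X_A/A})$. This proves the claim.

By $(*)$ and duality, $h^{n-2}(\Omega^1_X)\le\dim\HH^{n-2}(\DB^1_X)$. Thus $\rho_\C$ is an isomorphism, and
$$
H^{n-2}(\Omega^1_{X_A/A})\longrightarrow H^{n-2}(\Omega^1_X)
$$
is onto for every $A$.

Since $X$ is a reduced local complete intersection, $\Omega^1_{X_A/A}$ is flat over $A$. Its cohomology is therefore computed by a minimal complex $C^\bullet$ of finite free $A$-modules. The surjectivity just proved says that $C^{n-2}\to C^{n-1}$ is zero. A generator of $\omega_X$ lifts to $\omega_{X_A/A}$, by [DJ] and duality. Duality then gives
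$$
\Ext^1(\Omega^1_{X_A/A},\cO_{X_A})=\operatorname{coker}\bigl((C^n)^\vee\to(C^{n-1})^\vee\bigr),
$$
and this commutes with passage to quotients of $A$. The $T^1$-lifting theorem ([R1], [K1], [FM]) now shows that $X$ is unobstructed.
\end{proof}

We next describe $\cG$. For $\gamma\in\Q$, a metric on $E\otimes L^\gamma$ means the following. Each local generator $u$ of $L$ determines a metric on $E$, and squared norms are multiplied by $|a|^{2\gamma}$ when $u$ is replaced by $au$. The curvature does not depend on $u$.

\begin{proposition}
There are homogeneous ideals $J_0\supset J_1\supset\dots\supset J_m$ of $\Sym T^1$ whose degree one parts satisfy $(J_0)_1=T^1$ and $T^1/(J_m)_1=\cG$, with the following property.

For each $i\ge1$ there are a subvariety $V=V_i\subset P$, a rational number $\gamma=\gamma_i\in(0,1)$, a smooth dense affine open set $V^\circ\subset V$, a nonzero vector bundle $E$ on $V^\circ$, and a metric on $E\otimes L^\gamma$, such that:
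\begin{enumerate}
\item[(i)] For each local generator of $L$, the hermitian bundle $E$ is an orthogonal holomorphic summand of the top Hodge bundle of a polarized variation of Hodge structure with quasi-unipotent local monodromy. In particular the metric is Nakano semipositive.
\item[(ii)] Let $S$ be the sheaf on $V$ of holomorphic sections of $\omega_{V^\circ}\otimes E$ that are square integrable near each point of $V$. Then $S$ is coherent, and as graded $\Sym T^1$-modules
$$
\omega_X\otimes J_{i-1}/J_i\;\cong\;\bigoplus_{k\ge1}\pi_*(S\otimes L^k).
$$
\end{enumerate}
\end{proposition}

The proof is given at the end. Let $Y_i\subset P$ be the zero set of $J_i$, and put $Y=Y_m$. Then
$$
Y_0=\emptyset,\qquad Y_i=Y_{i-1}\cup V_i,\qquad \pi(Y)\subset Z.
$$
For hypersurface singularities $\pi$ is a closed embedding, so $Y=Z$ by (ii).

\begin{lemma}
If $(1-\gamma_i)L-\pi^*K_X$ is ample on $V_i$ for every $i$, then $H^1(X,\cG)=0$.
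\end{lemma}

\begin{proof}
The sheaf $\cG$ is an iterated extension of the sheaves $\pi_*(S\otimes L)\otimes\omega_X^{-1}$. By the Leray spectral sequence it is enough to show that
$$
H^1(V,S\otimes L\otimes\pi^*\omega_X^{-1})=0.
$$
Give the ample $\Q$-line bundle $L^{1-\gamma}\otimes\pi^*\omega_X^{-1}$ a Fubini--Study metric, with curvature form $\kappa$. Then $E'=E\otimes L\otimes\pi^*\omega_X^{-1}$ has a metric whose curvature is at least $\kappa$ in the sense of Nakano.

Let $\mathcal L^q$ be the sheaf on $V$ of $E'$-valued $(\dim V,q)$-forms $v$ on $V^\circ$ such that $v$ and $\bar\partial v$ are square integrable, with respect to $\kappa$, near each point of $V$. These sheaves are fine, and the kernel of $\bar\partial$ on $\mathcal L^0$ is $S\otimes L\otimes\pi^*\omega_X^{-1}$.

The manifold $V^\circ$ is Stein, and so is its intersection with any Stein open subset of $V$. On these manifolds Demailly's estimate ([D], Th\'eor\`eme 4.1) solves the $\bar\partial$-equation in $L^2$ for $q\ge1$; it does not require $\kappa$ to be complete. So $\mathcal L^\bullet$ is a fine resolution whose global sections are exact in positive degrees.
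\end{proof}

It remains to find positivity for $L$. This comes from the following adjunction formula and cone theorem. They hold for every admissible $X$, with no assumption on $K_X$.

\begin{proposition}
Suppose that $V=V_i$ is not contained in $Y_{i-1}$. Let $V'$ be the normalization of $V$, and let $D$ be the pullback of $\pi^*K_X+\gamma L$ to $V'$.
\begin{enumerate}
\item[(i)] There is a resolution $\mu:\widehat V\to V'$ on which
$$
\mu^*D\sim_\Q K_{\widehat V}+\Delta+\Lambda.
$$
Here $\Lambda$ is a nef $\Q$-divisor, $\Delta$ is a $\Q$-divisor with simple normal crossing support, $\mu_*\Delta\ge0$, and every component of $\Delta$ with coefficient at least $1$ lies over $Y_{i-1}$.
\item[(ii)] Let $\Gamma\ge0$ be a $\Q$-Cartier divisor on $V'$, and let $\epsilon\ge0$ be rational and sufficiently small. For any ample $\Q$-divisor $H$ put $D'=D+\epsilon\Gamma+H$. Then $\overline{NE}(V')$ is spanned by
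\begin{itemize}
\item its part on which $D'\ge0$;
\item the closed cone generated by the curves lying over $Y_{i-1}$;
\item rational curves $C$ with $0<-D'\cdot C\le2\dim V$.
\end{itemize}
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Regard the $J_i$ as ideal sheaves on $P$. By Proposition 4(ii),
$$
J_{i-1}/J_i\cong S\otimes\pi^*\omega_X^{-1},
$$
which is a nonzero torsion-free $\cO_V$-module. At the generic point of $V$ the ideal $J_{i-1}$ is the unit ideal, so $J_i$ is the maximal ideal there. The natural map $J_{i-1}/J_i\to\cO_V$ is therefore defined and injective. It identifies $S\otimes\pi^*\omega_X^{-1}$ with the ideal $\mathfrak a=J_{i-1}\cO_V$. After shrinking $V^\circ$ we obtain
$$
E\cong\omega_{V^\circ}^{-1}\otimes\pi^*\omega_X .
$$

Choose $\mu$ to be an isomorphism over $V^\circ$, with $\widehat V\setminus V^\circ=\bigcup B_j$ a simple normal crossing divisor. The metric on $E\otimes L^\gamma$ is now a metric over $V^\circ$ on the $\Q$-line bundle $\mu^*D-K_{\widehat V}$. It is a semipositive Hodge metric. By the norm estimates of [Sch] and [CKS], the squared norm of a local frame is $e^{-\psi}$, where
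$$
\psi=\sum a_j\log|z_j|^2+\psi_0 .
$$
Here $z_j$ is a local equation of $B_j$, the $a_j$ are rational, and $\psi_0$ extends across the boundary as a plurisubharmonic function with zero Lelong numbers (see [FF]).

Put $\Delta=\sum a_jB_j$ and $\Lambda=\mu^*D-K_{\widehat V}-\Delta$. Then $\Lambda$ has a semipositive singular metric with zero Lelong numbers, so it is nef.

A meromorphic function $h$ is a section of $\mathfrak a$ exactly when $|h|^2e^{-\psi}$ is locally integrable on $\widehat V$. So $\mathfrak a$ is the direct image of $\cO_{\widehat V}(-\lfloor\Delta\rfloor)$. Since $\mathfrak a\subset\cO_V$, we have $\lfloor\mu_*\Delta\rfloor\ge0$, that is, $\mu_*\Delta\ge0$. Since $\mathfrak a$ contains $1$ away from $Y_{i-1}$, every component with $a_j\ge1$ lies over $Y_{i-1}$.

(ii) For small $\epsilon$, the pair $(\widehat V,\Delta+\epsilon\mu^*\Gamma)$ is sub-klt away from the preimage of $Y_{i-1}$. The divisor $\Lambda+\mu^*H$ is nef and big. So it is $\Q$-linearly equivalent to a general effective ample $\Q$-divisor plus an arbitrarily small multiple of a fixed effective divisor. Choose such a representative $\Lambda'$ so that adding it preserves the sub-klt property.

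Then $\Theta=\mu_*(\Delta+\epsilon\mu^*\Gamma+\Lambda')$ is effective, $K_{V'}+\Theta\sim_\Q D'$, and $(V',\Theta)$ is klt away from the preimage of $Y_{i-1}$. Now apply the cone theorem for arbitrary pairs ([Fu1], Theorem 1.1). It says that $\overline{NE}(V')$ is spanned by its $(K_{V'}+\Theta)$-nonnegative part, by classes coming from the non-lc locus, and by rational curves $C$ with $0<-(K_{V'}+\Theta)\cdot C\le2\dim V'$.
\end{proof}

We can now finish the proof of Theorem 2. In each case we prove a positivity statement on $Y_i$ by induction on $i$. It is enough to check it on $V'$, where $V=V_i\not\subset Y_{i-1}$. Since $L$ is $\pi$-ample, we may assume that $\pi(V)$ is not a point. We omit pullbacks from the notation.

For (iii) we show more generally that if $-K_X$ is nef and $L$ is nonnegative on every rational curve in $Y$, then $L$ is nef on $Y$. Apply Proposition 6(ii) with $\Gamma=0$. The divisor $\gamma L+H=D'-K_X$ is nonnegative on all three kinds of generators. So it is nef for every ample $H$, and $L$ is nef on $V$.

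For (ii) we show that $L-K_X$ is nef on $Y$. Again take $\Gamma=0$, and consider
$$
\gamma(L-K_X)+H=D'-(1+\gamma)K_X .
$$
This is nonnegative on the first two kinds of generators. A curve $C$ of the third kind is not contracted by $\pi$, because $D'$ is $\pi$-ample. Its image is therefore a rational curve in $Z$, and
$$
-K_X\cdot C\ \ge\ 2e\ \ge\ 2\dim V\ \ge\ -D'\cdot C .
$$
So the divisor is nonnegative on $C$ too, and $L-K_X$ is nef on $Y$. It is also $\pi$-ample. Hence
$$
(1-\gamma_i)L-K_X=(1-\gamma_i)(L-K_X)-\gamma_iK_X
$$
is ample on $Y$ for every $i$. Lemmas 5 and 3 give (ii).

For (i) we show that $L$ is ample on $Y$. Since $Z$ contains no rational curve, every rational curve in $Y$ is contracted by $\pi$. So $L$ is nef on $Y$, by the argument for (iii).

We claim that $L$ is big on $V$. After blowing up $\widehat V$, we have a morphism $f:\widehat V\to B$ with connected fibres, where $B$ is smooth, projective and generically finite over $\pi(V)$. By hypothesis $K_B$ is big. Choose $k>0$ so that $K_{\widehat V}+kL$ is big on the general fibre of $f$.

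Then $K_{\widehat V/B}+kL$ is pseudoeffective. Indeed, by twisted weak positivity ([C], Theorem 4.13), $K_{\widehat V/B}+\Xi$ is pseudoeffective whenever $\Xi$ is a klt boundary and $K_{\widehat V}+\Xi$ is $\Q$-effective on the general fibre. Take $\Xi$ equivalent to $kL$ plus a small ample divisor, and pass to the limit.

Since $L$ is nef and $\pi$-ample, its sum with any ample $\Q$-divisor from $X$ is ample on $V$. So $L+f^*K_B$ is big. Adding these divisors and the nef divisor $\Lambda$, we see that $K_{\widehat V}+\Lambda+(k+1)L$ is big. Push it forward to $V'$ and add $\mu_*\Delta\ge0$. By Proposition 6(i) the result is $(\gamma+k+1)L$. This proves the claim.

Now write $L\sim_\Q H_0+\Gamma$ on $V'$, with $H_0$ ample and $\Gamma\ge0$. Apply Proposition 6(ii) with $\epsilon>0$ and $H=\frac\epsilon2H_0$, so that
$$
D'\sim_\Q(\gamma+\epsilon)L-\tfrac\epsilon2H_0 .
$$
For small $\epsilon$ this divisor is $\pi$-ample, so it is positive on every rational curve in $V'$. By induction it is also ample on the preimage of $Y_{i-1}$. Therefore $D'$ is nef, and $L$ is ample on $V$. Lemmas 5 and 3 give (i). \qed

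\begin{proof}[Proof of Proposition 4]
We begin with the facts we need about the microlocal $V$-filtration ([S1], [S3]). Let $g$ be a regular function on a smooth variety $W$. Let $z$ be the coordinate on its target and put $s=-\partial_zz$. The module $\cO_W[\partial_z^{\pm1}]\delta_g$ has a decreasing, discrete filtration $V^\alpha$, indexed by $\Q$, with $s+\alpha$ nilpotent on $\Gr_V^\alpha$. It is also filtered by the order $F$ in $\partial_z$. On $\Gr^F_0=\cO_W$, the filtration $V$ induces a filtration by ideals $\tV^\alpha$.

Let $\cP$ be the non-unipotent part of the vanishing cycle mixed Hodge module of $g$. Its underlying filtered module is $\bigoplus_{0<\gamma<1}\Gr_V^\gamma$, and this is the eigenspace decomposition for the semisimple part of the monodromy. Up to a shift, the weight filtration is the monodromy filtration of the nilpotent part of $s$. Multiplication by $\partial_z^p$ gives isomorphisms
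\begin{equation}
\Gr_{\tV}^{p+\gamma}\cO_W\cong\Gr^F_p\Gr_V^\gamma .\tag{$**$}
\end{equation}

{\it The local picture.} Let $f_1,\dots,f_c$ generate $I$ on an open set $U\subset M$. Take $W=U\times\C^c$ and $g=\sum y_jf_j$. The quotient of $\cO_U[y]$ by the Jacobian ideal of $g$ is $\Sym T^1$. The ideals $\tV^\alpha$ are homogeneous in $y$.

Let $B_f=\cO_U[\partial_{t_1},\dots,\partial_{t_c}]\delta_f$, with its $V$-filtration and its filtration $F$ by order. We use the following results of [CDMO].
\begin{itemize}
\item A form $h(y)$ of degree $k$ lies in $\tV^\alpha$ if and only if $h(\partial_t)\delta_f\in V^{\alpha-k}B_f+F_{k-1}B_f$.
\item Since $X$ has rational singularities, its minimal exponent is greater than $c$. That is, $\delta_f\in V^cB_f$ and $F_1B_f\subset V^{>c-1}B_f$.
\item The sheaf $F_1\mathcal H^c_X(\cO_M)$ is the image of $F_1B_f\cap V^cB_f$ under
$$
\Bigl(h_0+\sum h_j\partial_{t_j}\Bigr)\delta_f\longmapsto\frac{h_0+\sum h_j/f_j}{f_1\cdots f_c}.
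$$
\end{itemize}

The first two give $\tV^c=\cO_W$, and show that $\tV^{>c}$ contains every form of degree one. For any vector field $\xi$ we have $\xi\delta_g=-\xi(g)\partial_z\delta_g$, so $\tV^{c+1}$ contains the Jacobian ideal. The ideals between $\tV^{>c}$ and $\tV^{c+1}$ are thus ideals of $\Sym T^1$. By the first and third results, the degree one part of $\cO_W/\tV^{c+1}$ is $\cG$. Finally, $(**)$ gives
$$
F_{c-1}\cP=0,\qquad F_c\cP=\bigoplus_{0<\gamma<1}\Gr_{\tV}^{c+\gamma}\cO_W .
$$

{\it The global picture.} Choose forms $\Phi_1,\dots,\Phi_r$ of one degree $d$ that generate $I$. Let $W$ be the total space of $\cO_M(-d)^{\oplus r}$, with the function $g=\sum y_j\Phi_j$. Near a point of $X$, some $c$ of the $\Phi_j$ generate $I$. After a linear change of the $y_j$, the pair $(W,g)$ is then the product of the local model with $\C^{r-c}$, and $g$ does not depend on the last factor.

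The inclusion $\cN\subset\cO_X(d)^{\oplus r}$ makes the critical scheme of $g$ an affine space bundle over $\Sigma=\Spec\Sym T^1$, whose fibres are these factors $\C^{r-c}$. On the critical scheme, $\omega_W$ is the product of $\omega_X$ and the relative canonical bundle over $\Sigma$.

Pass from $\cP$ to its weight-graded pieces, decompose them by strict support, and choose polarizations invariant under the semisimple part of the monodromy. In the local product charts all these data are constant along $\C^{r-c}$. So the resulting ideals, sheaves and Hodge metrics descend to $\Sigma$, with $\omega_W$ replaced by $\omega_X$. They can be computed in the local model.

These operations refine the filtration $\tV^\alpha$, $c<\alpha\le c+1$, to a chain of ideals $J_0\supset\dots\supset J_m$, from which we omit repetitions. Each quotient $\omega_X\otimes J_{i-1}/J_i$ is one eigenspace, say the one indexed by $\gamma$, of the first nonzero Hodge piece of a pure Hodge module $\mathcal Q$. Here $\mathcal Q$ is regarded as a right module, and it has strict support some variety $C\subset\Sigma$.

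Scaling $y$ and $z$ together preserves $V$, $F$ and $s$. Hence it preserves the weight filtration and each strict support summand. So the $J_i$ are homogeneous, and $C$ is a cone.

{\it Homogeneity.} Let $\theta=\sum_{j\le c}y_j\partial_{y_j}$. We have $\theta\delta_g=s\delta_g$ and $\partial_z^{-j}s=(s+j)\partial_z^{-j}$. So $\theta$ acts as $k+s$ on any element $\sum_j h_j\partial_z^{-j}\delta_g$ with $\deg h_j=k-j$. On a weight-graded piece of $\Gr_V^{c+\gamma}$, the operator $s$ acts as $-c-\gamma$. The volume form $dy_1\wedge\dots\wedge dy_c$ has weight $c$. Thus a section $\sigma$ of $\omega_X\otimes J_{i-1}/J_i$ of degree $k$ satisfies
\begin{equation}
-\sigma\cdot\theta=(k-\gamma)\,\sigma\tag{$*{*}*$}
\end{equation}
in the right module $\mathcal Q$.

The first nonzero Hodge piece is killed by the ideal of $C$. If $C$ lay in the zero section, we would get $\sigma\cdot\theta=0$, which is impossible since $\gamma\notin\mathbb Z$. So $C$ is the cone over a subvariety $V\subset P$.

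Choose a smooth affine open set $V^\circ\subset V$ such that $\mathcal Q$ is a variation of Hodge structure on the $\C^*$-bundle $C^\circ\subset C$ over $V^\circ$. Its local monodromy is quasi-unipotent. Let $\mathcal E$ be the $\gamma$-eigenspace of its top Hodge bundle. This is Nakano semipositive by the curvature formula for Hodge bundles [Sch].

By Saito's description of the first Hodge piece [S2], in the $L^2$ form given in [SZ], the sheaf $\omega_X\otimes J_{i-1}/J_i$ consists of the sections of $\omega_{C^\circ}\otimes\mathcal E$ that are square integrable near each point of $C$. On $C^\circ$ this sheaf is $\C^*$-equivariant, so it is the pullback of $\omega_{V^\circ}\otimes E$ for a vector bundle $E$ on $V^\circ$. A local generator $u$ of $L$ is a fibre coordinate on $C^\circ$. It identifies $E$ with the restriction of $\mathcal E$ to the slice $u=1$, and we give $E$ the Hodge metric of that slice.

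On $C^\circ$, the left side of $(*{*}*)$ is the Lie derivative of $\sigma$ with respect to the flat connection. The metric on the top Hodge bundle is, up to sign, the flat polarization. So for $\sigma$ of degree $k$, the measure $|\sigma|^2$ has the form
$$
|\sigma|^2=|u|^{2(k-\gamma)}\,\Bigl|\frac{du}{u}\Bigr|^2\cdot\bigl|\sigma|_{u=1}\bigr|^2 .
$$
This shows that the metrics of the slices fit together to a metric on $E\otimes L^\gamma$, which gives (i).

The same formula shows that $\sigma$ is locally square integrable on $C$ exactly when $k>\gamma$ and $\sigma|_{u=1}$ is locally square integrable on $V$. Since $0<\gamma<1$, the first condition means $k\ge1$. Finally, $S$ is coherent because it is the sheaf on $P$ associated with the graded module $\omega_X\otimes J_{i-1}/J_i$. This gives (ii).
\end{proof}

\begin{remark}
The proof of Theorem 2(i) uses only that $Z$ contains no rational curve and that finitely many subvarieties $\pi(V_i)$ are points or of general type. Under the first condition alone, $L$ is still nef on $Y$. However $H^1(X,\cG)$ need not vanish; it is nonzero for an elliptic curve of transversal $A_1$ points on a threefold. We have not been able to decide whether an obstructed admissible Calabi--Yau variety must be singular along a rational curve.
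\end{remark}

\subsection*{Acknowledgment}
Several ideas used here are borrowed. The function $\sum y_jf_j$ is used as in [CDMO]. For divisors in a manifold, Schnell and Yang [SY] studied the centres of minimal exponent and proved vanishing theorems for twisted vanishing cycle modules; Proposition 4 and Lemma 5 follow their point of view. The $L^2$ resolution in Lemma 5 is that of [SZ]. Proposition 6 is modelled on Kawamata's subadjunction [K2], and the induction over the $Y_i$ on Fujino's treatment of Mori hyperbolicity [Fu2].

\subsection*{References}
\begin{description}\small
\item[{[C]}] Campana, F.: `Orbifolds, special varieties and classification theory'. Ann. Inst. Fourier {\bf 54} (2004).
\item[{[CDMO]}] Chen, Q., Dirks, B., Musta\c t\u a, M., Olano, S.: `$V$-filtrations and minimal exponents for local complete intersections'. J. reine angew. Math. {\bf 811} (2024).
\item[{[CKS]}] Cattani, E., Kaplan, A., Schmid, W.: `Degeneration of Hodge structures'. Ann. of Math. {\bf 123} (1986).
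\item[{[D]}] Demailly, J.-P.: `Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete'. Ann. Sci. \'ENS {\bf 15} (1982).
\item[{[DJ]}] Du Bois, P., Jarraud, P.: `Une propri\'et\'e de commutation au changement de base des images directes sup\'erieures du faisceau structural'. C. R. Acad. Sci. Paris {\bf 279} (1974).
\item[{[FF]}] Fujino, O., Fujisawa, T.: `On semipositivity theorems'. Math. Res. Lett. {\bf 26} (2019).
\item[{[FL1]}] Friedman, R., Laza, R.: `Higher Du Bois and higher rational singularities'. Duke Math. J. {\bf 173} (2024).
\item[{[FL2]}] Friedman, R., Laza, R.: `Deformations of singular Fano and Calabi--Yau varieties'. arXiv:2203.04823.
\item[{[FM]}] Fantechi, B., Manetti, M.: `On the $T^1$-lifting theorem'. J. Algebraic Geom. {\bf 8} (1999).
\item[{[Fr]}] Friedman, R.: `Unobstructed deformations for singular Calabi--Yau varieties'. arXiv:2506.09857.
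\item[{[Fu1]}] Fujino, O.: `Fundamental theorems for the log minimal model program'. Publ. RIMS {\bf 47} (2011).
\item[{[Fu2]}] Fujino, O.: `Cone theorem and Mori hyperbolicity'. arXiv:2102.11986.
\item[{[G1]}] Gross, M.: `Deforming Calabi--Yau threefolds'. Math. Ann. {\bf 308} (1997).
\item[{[G2]}] Gross, M.: `The deformation space of Calabi--Yau $n$-folds with canonical singularities can be obstructed', in: {\it Mirror Symmetry II}, AMS/IP 1997.
\item[{[I]}] Imagi, Y.: `Deformations of compact Calabi--Yau and Fano varieties with isolated singularities'. arXiv:2609.00758.
\item[{[K1]}] Kawamata, Y.: `Unobstructed deformations: a remark on a paper of Z. Ran'. J. Algebraic Geom. {\bf 1} (1992); erratum, {\bf 6} (1997).
\item[{[K2]}] Kawamata, Y.: `Subadjunction of log canonical divisors, II'. Amer. J. Math. {\bf 120} (1998).
\item[{[MP]}] Musta\c t\u a, M., Popa, M.: `Hodge filtration on local cohomology, Du Bois complex and local cohomological dimension'. Forum Math. Pi {\bf 10} (2022).
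\item[{[Na]}] Namikawa, Y.: `On deformations of Calabi--Yau 3-folds with terminal singularities'. Topology {\bf 33} (1994).
\item[{[Ni]}] Ning, H.: `Deformations, local freeness, and base change for higher Du Bois singularities'. arXiv:2608.07849.
\item[{[R1]}] Ran, Z.: `Deformations of manifolds with torsion or negative canonical bundle'. J. Algebraic Geom. {\bf 1} (1992).
\item[{[R2]}] Ran, Z.: `Unobstructedness of Calabi--Yau orbiKleinfolds'. arXiv preprint, August 1993.
\item[{[S1]}] Saito, M.: `Mixed Hodge modules'. Publ. RIMS {\bf 26} (1990).
\item[{[S2]}] Saito, M.: `On Koll\'ar's conjecture'. Proc. Sympos. Pure Math. {\bf 52}, Part 2 (1991).
\item[{[S3]}] Saito, M.: `On microlocal $b$-function'. Bull. Soc. Math. France {\bf 122} (1994).
\item[{[Sch]}] Schmid, W.: `Variation of Hodge structure: the singularities of the period mapping'. Invent. Math. {\bf 22} (1973).
\item[{[SY]}] Schnell, C., Yang, R.: `Higher multiplier ideals'. arXiv:2309.16763.
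\item[{[SZ]}] Shentu, J., Zhao, C.: `$L^2$-Dolbeault resolution of the lowest Hodge piece of a Hodge module'. arXiv:2104.04905.
\item[{[Te]}] Tenie, A.: `Global smoothing of singular Fano and Calabi--Yau varieties'. arXiv:2602.07615.
\item[{[Ti]}] Tian, G.: `Smoothing 3-folds with trivial canonical bundle and ordinary double points', in: {\it Essays on Mirror Manifolds}, International Press 1992.
\end{description}

\end{document}
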